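\documentclass[11pt]{amsproc}
\usepackage[hmargin=3.2cm,vmargin=3.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Hi}{H^\infty}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[definition]{Question}
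\numberwithin{equation}{section}

\begin{document}

\title{Ulam stability for bounded analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost multiplicative functionals on $H^\infty$ are close to multiplicative ones, solving a problem of Johnson and Jarosz. The estimate is linear in the defect. It also holds for nonlinear maps, for all Douglas algebras, and for maps into abelian von Neumann algebras. We show that stability fails for maps into general abelian C*-algebras, and we determine which quotients of $H^\infty$ by inner functions are stable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{J86}, B.~E.~Johnson studied Ulam's stability problem \cite{Ul} for characters of a commutative Banach algebra $A$. He called $A$ \emph{AMNM} (almost multiplicative functionals are near multiplicative ones) if for every $\varepsilon>0$ there is $\delta>0$ such that each bounded linear functional with
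\[
|\varphi(ab)-\varphi(a)\varphi(b)|\le\delta\|a\|\|b\|\qquad(a,b\in A)
\]
is within $\varepsilon$ of a character or of zero. The case of $\Hi$, the algebra of bounded analytic functions on the unit disc $\bbD$, was left open. Jarosz \cite{Ja} posed it as the question whether $\Hi$ has an `almost corona'. Carleson's theorem says that every character is a weak* limit of point evaluations, and the question is whether almost multiplicative functionals can stay far from all such limits. We know of no earlier solution.

We allow nonlinear maps, following the work of McKenney--Vignati \cite{MV} and Alekseev--Farah--Thom \cite{AFT} on C*-algebras. The closed unit ball of $A$ is denoted $A_1$. Homomorphisms are complex linear and may be zero.

\begin{definition}
Let $A,B$ be Banach algebras and $0<\delta\le1$. A map $\varphi\colon A\to B$ is a \emph{$\delta$-homomorphism} if, whenever $a,b\in A_1$ and $|\lambda|\le1$, we have $\|\varphi(a)\|\le2$ and
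\begin{align*}
\|\varphi(a+b)-\varphi(a)-\varphi(b)\|&\le\delta,\\
\|\varphi(ab)-\varphi(a)\varphi(b)\|&\le\delta,\\
\|\varphi(\lambda a)-\lambda\varphi(a)\|&\le\delta.
\end{align*}
We write $d(\varphi,\psi)=\sup_{a\in A_1}\|\varphi(a)-\psi(a)\|$.
\end{definition}

A functional as in Johnson's definition satisfies $\|\varphi\|^2\le\|\varphi\|+\delta$, so it is a $\delta$-homomorphism. The earlier results closest to ours are these.

\begin{theorem}\label{T.Known}
\begin{enumerate}
\item[]
\item The algebras $C(X)$ and the disc algebra are AMNM, by Johnson \cite{J86}.
\item Uniform algebras with one generator are AMNM, by Jarosz \cite{Ja}.
\item\label{I.Sidney} Some uniform algebra is not AMNM, by Sidney \cite{Si}.
\item Nonlinear approximate $*$-homomorphisms from an abelian C*-algebra into an abelian C*-algebra or a von Neumann algebra are close to $*$-homomorphisms, by Alekseev--Farah--Thom \cite{AFT}; see also \v Semrl \cite{Se}.
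\item For von Neumann algebra targets, the same holds exactly when the domain is a nuclear C*-algebra \cite{Nuc}. \qed
\end{enumerate}
\end{theorem}

By \eqref{I.Sidney}, no stability theorem for the present notion of approximate homomorphism can cover arbitrary domains, even with target $\bbC$. Our main result, proved as Theorem~\ref{T.Main+}, covers $\Hi$. A \emph{Douglas algebra} is a closed subalgebra of $L^\infty(\partial\bbD)$ that contains $\Hi$.

\begin{thm}\label{T.Main}
There is a constant $C$ with the following property. If $A$ is $\Hi$ or any other Douglas algebra, $M$ is an abelian von Neumann algebra, and $\varphi\colon A\to M$ is a $\delta$-homomorphism, then some homomorphism $\Phi\colon A\to M$ satisfies $d(\varphi,\Phi)\le C\delta$. In particular, $\Hi$ is AMNM.
\end{thm}

The linear rate is optimal, as one sees by multiplying a character by $1+\delta/2$.

The corona theorem shows that an approximate character nearly agrees with a point evaluation on any $k$ functions, provided that $\delta$ is small in terms of $k$. The difficulty is to remove the dependence on $k$. Corona theorems for infinitely many functions, such as \cite{Uc}, do not do this directly, because each term of a B\'ezout identity contributes a new error. We prove instead a Helly-type theorem, which makes no algebraic assumption on $\varphi$.

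\begin{definition}
Let $\varphi\colon\Hi_1\to\bbC$ be a function and $\gamma>0$. A point $z\in\bbD$ is a \emph{$\gamma$-witness} for $F\subseteq\Hi_1$ if $|f(z)-\varphi(f)|\le\gamma$ for all $f\in F$. We call $\varphi$ \emph{$(k,\gamma)$-local} if every set of at most $k$ functions in $\Hi_1$ has a $\gamma$-witness.
\end{definition}

The following is proved in \S\ref{S.Groups}.

\begin{thm}\label{T.Helly}
For every $\varepsilon>0$ there are $k$ and $\gamma>0$ such that every $(k,\gamma)$-local function $\varphi$ satisfies $d(\varphi,m)\le\varepsilon$ for some character $m$ of $\Hi$.
\end{thm}

One step of the proof resembles \cite[\S3]{AFT}. There an approximate homomorphism is first replaced, using Kazhdan's theorem \cite{Ka}, by an exact homomorphism of the unitary group viewed as a discrete group. In the scalar abelian case this group character is then shown to come from a point. Once the relations are exact, they can be combined any number of times at no cost.

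The only unitaries in $\Hi$ are the constants, so we have to produce the group. Suppose that $N$ functions separate $\varphi$ from all points of the disc. A stopping time argument labels regions of the disc by $1,\dots,N$. Each self-adjoint unitary $u\in\{\pm1\}^N$ of $\ell_\infty^N$ then assigns signs to the regions, and these signs can be read from the moduli of three analytic functions. This turns $\varphi$ into an exact character of $\{\pm1\}^N$, with rounding in place of Kazhdan's averaging. The character selects a single label, and this gives a contradiction. The stopping time is of the kind introduced by Carleson \cite{Ca}. The reading of signs is a uniform relative of Bishop's description \cite{Bi} of the continuous functions on the character space of $\Hi$.

The assumption on the target in Theorem~\ref{T.Main} cannot be weakened to that of being an abelian C*-algebra. This is in contrast with the self-adjoint case in Theorem~\ref{T.Known}. The following is proved in \S\ref{S.Counter}.

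\begin{thm}\label{T.Counter}
There is a compact Hausdorff space $Y$ such that for every $0<\delta\le1$ some linear $\delta$-homomorphism $\Hi\to C(Y)$ has distance at least $1-\delta$ from every homomorphism.
\end{thm}

Let $\rho$ be the pseudohyperbolic metric. Following Gorkin--Mortini--Nikolski \cite{GMN}, an inner function $u$ has the \emph{weak embedding property} if for every $\varepsilon>0$ there is $\eta>0$ such that each $z$ with $|u(z)|<\eta$ is within $\rho$-distance $\varepsilon$ of a zero of $u$. The next result is proved in \S\ref{S.Quotients}, where we also compare it with a statement in \cite{Ja}.

\begin{coro}\label{C.Quotient}
Let $u$ be a nonconstant inner function. Then $\Hi/u\Hi$ is AMNM if and only if $u$ has the weak embedding property.
\end{coro}

In \S\ref{S.General} we show that approximate characters are local. The stopping time construction occupies \S\ref{S.Carleson}, and the passage to groups is in \S\ref{S.Groups}. In \S\ref{S.Closure} we obtain the linear estimate and extend it to other domains and targets. Examples are in \S\ref{S.Examples}, and \S\ref{S.Open} lists some questions.

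\section{General results}\label{S.General}

The main result of this section, Proposition~\ref{P.Local}, reduces the stability problem to Theorem~\ref{T.Helly}.

We write $\fM$ for the character space of $\Hi$, $f(m)$ for $m(f)$, and $\ev_z$ for evaluation at $z$. By the Schwarz--Pick lemma,
\begin{equation}\label{eq.SP}
\|\ev_z-\ev_\zeta\|\le2\rho(z,\zeta).
\end{equation}

\begin{lemma}\label{L.Basic}
Let $A$ be a unital Banach algebra and $\varphi\colon A\to\bbC$ a $\delta$-homomorphism.
\begin{enumerate}
\item\label{B.1} If $a_1,\dots,a_n\in A_1$ and $\sum|\lambda_j|\le1$, then $|\varphi(\sum\lambda_ja_j)-\sum\lambda_j\varphi(a_j)|\le2n\delta$.
\item\label{B.2} If $a,a'\in A_1$ and $\|a-a'\|\le\delta$, then $|\varphi(a)-\varphi(a')|\le4\delta$.
\item\label{B.3} Either $|\varphi(1)-1|\le2\delta$ or $d(\varphi,0)\le5\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{B.1} All partial sums lie in $A_1$. Use homogeneity $n$ times and additivity $n-1$ times.

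\eqref{B.2} Write $a-a'=\delta c$ with $c\in A_1$. Then $|\varphi(\delta c)|\le3\delta$, and additivity costs one more $\delta$.

\eqref{B.3} We have $|\varphi(1)|\,|\varphi(1)-1|\le\delta$, and one of the two factors is at least $1/2$. If $|\varphi(1)|\le2\delta$, then $|\varphi(a)|\le|\varphi(a)\varphi(1)|+\delta\le5\delta$ for $a\in A_1$.
\end{proof}

We call $\varphi$ \emph{almost unital} if $|\varphi(1)-1|\le2\delta$.

We use the corona theorem with bounds (\cite{Ca}, \cite[Chapter~VIII]{Ga}). It says that for all $k$ and $\eta>0$ there is $K\ge1$ such that if $g_1,\dots,g_k\in\Hi_1$ and $\max_j|g_j|\ge\eta$ on $\bbD$, then $\sum g_jh_j=1$ for some $h_j\in\Hi$ of norm at most $K$. In particular, $\bbD$ is dense in $\fM$.

\begin{proposition}\label{P.Local}
For all $k$ and $\gamma>0$, if $\delta$ is sufficiently small, then every almost unital $\delta$-homomorphism $\varphi\colon\Hi\to\bbC$ is $(k,\gamma)$-local.
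\end{proposition}

\begin{proof}
Suppose that $f_1,\dots,f_k\in\Hi_1$ have no $\gamma$-witness, and put $g_j=(f_j-\varphi(f_j))/3$. Then $g_j\in\Hi_1$ and $\max_j|g_j|>\gamma/3$ on $\bbD$. Lemma~\ref{L.Basic}\eqref{B.1} gives
\[
|\varphi(g_j)|\le\tfrac13|\varphi(f_j)|\,|1-\varphi(1)|+4\delta\le6\delta.
\]
Take $K$ and $h_j$ from the corona theorem with $\eta=\gamma/3$, and let $a_j=g_jh_j/K$. Then $|\varphi(a_j)|\le13\delta$, and the average of the $a_j$ is the constant function $1/(kK)$. Hence
\[
\frac{1-2\delta}{kK}-\delta\le\Bigl|\varphi\Bigl(\frac1{kK}\Bigr)\Bigr|\le13\delta+2k\delta.
\]
This is false for small $\delta$.
\end{proof}

\section{Carleson families}\label{S.Carleson}

The main result of this section is Proposition~\ref{P.Decomposition}. What matters is that its constants do not depend on the number of functions. In this section and the next we replace $\bbD$ by the upper half-plane $\bbH$, and write $z=x+iy$. Area measure is $dA$, and $C$ and $c$ denote positive absolute constants. Put
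\[
\rho(z,\zeta)=\frac{|z-\zeta|}{|z-\bar\zeta|},\qquad G(z,\zeta)=-\log\rho(z,\zeta).
\]
Distances refer to the metric $\rho$ unless we say otherwise. We have
\begin{equation}\label{eq.G}
1-\rho^2=\frac{4y\im\zeta}{|z-\bar\zeta|^2},\qquad \frac{1-\rho^2}2\le G\le\frac{1-\rho^2}{2\rho^2}.
\end{equation}
If $\sum_jG(z,\zeta_j)$ is finite for some $z$, then the Blaschke product $B$ with zeros $\zeta_j$ exists and $-\log|B|=\sum_jG(\cdot,\zeta_j)$.

For a dyadic interval $I=[x_I,x_I+|I|)$ let $A_I(w)=x_I+|I|w$. This map preserves $\rho$. Let
\[
T=[0,1)\times[\tfrac12,1),\qquad T^+=(-\tfrac18,\tfrac98)\times(\tfrac38,\tfrac98),
\]
and put $T(I)=A_I(T)$ and $T^+(I)=A_I(T^+)$. The boxes $T(I)$ partition $\bbH$. The centre of $T(I)$ is denoted $z_I$.

Call $I$ and $J$ \emph{adjacent} if the closures of $T(I)$ and $T(J)$ meet. In that case the closures of $I$ and $J$ meet and $|J|\le2|I|$. Each interval is adjacent to nine intervals, itself included, and $T^+(I)$ meets $T(J)$ only if $I$ and $J$ are adjacent.

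We fix $r=1/100$. Since $|z-\bar\zeta|\le|z-\zeta|+2\im\zeta$, we have
\begin{equation}\label{eq.r}
\zeta\in T(I)\ \text{ and }\ \rho(z,\zeta)\le2r\quad\Longrightarrow\quad|z-\zeta|<|I|/16.
\end{equation}

\begin{definition}
A family $\cS$ of dyadic intervals is \emph{$\Lambda$-Carleson}, where $\Lambda\ge1$, if $\sum_{I\in\cS,\,I\subseteq K}|I|\le\Lambda|K|$ for every dyadic interval $K$. We write $T(\cS)=\bigcup_{I\in\cS}T(I)$, and $\cS^+$ for the family of intervals adjacent to a member of $\cS$.
\end{definition}

If $\cS$ is $\Lambda$-Carleson, then $\cS^+$ is $C\Lambda$-Carleson. Indeed, an interval adjacent to a dyadic subinterval of $K$ lies in the parent of $K$ or in one of the two neighbouring dyadic intervals of length $2|K|$.

\begin{proposition}\label{P.Decomposition}
For every $0<\beta<1$ there are $0<\alpha<\beta/2$ and $\Lambda$ with the following property. If $g_1,\dots,g_N\in\Hi_1$ and $\max_j|g_j|>\beta$ on $\bbH$, then there are a $\Lambda$-Carleson family $\cS$ and labels $t(I)\in\{1,\dots,N\}$, for all dyadic $I$, such that
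\begin{enumerate}
\item\label{D.1} $|g_{t(I)}|\ge\alpha$ on $T(I)$ whenever $I\notin\cS$, and
\item\label{D.2} $t(I)=t(J)$ whenever $I,J\notin\cS$ are adjacent.
\end{enumerate}
\end{proposition}

We need two standard estimates, and include their proofs. The second is a variant of \cite[Theorem~VIII.3.2]{Ga}.

\begin{lemma}\label{L.Green}
Let $\cS$ be $\Lambda$-Carleson and $z\in\bbH$.
\begin{enumerate}
\item\label{G.1} If $\zeta_I\in T(I)$ for $I\in\cS$, then the sum of $G(z,\zeta_I)$ over those $I\in\cS$ with $\rho(z,\zeta_I)\ge r$ is at most $C\Lambda$.
\item\label{G.2} $\int_{T(\cS)}G(z,\zeta)(\im\zeta)^{-2}\,dA(\zeta)\le C\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{G.1} By \eqref{eq.G} it suffices to bound $\sum_{I\in\cS}y|I|/|z-\bar\zeta_I|^2$. For $j\ge0$ consider those $I$ with $2^jy\le|z-\bar\zeta_I|<2^{j+1}y$. They lie in two dyadic intervals of length at most $C2^jy$, so their total length is at most $C\Lambda2^jy$. They therefore contribute at most $C\Lambda2^{-j}$.

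\eqref{G.2} The integral over $\{\zeta:\rho(z,\zeta)<r\}$ is a finite absolute constant, by invariance. For the rest, substitute $\zeta=A_I(p)$ in each box, apply \eqref{G.1} for each fixed $p\in T$, and use $\int_T(\im p)^{-2}dA(p)=1$.
\end{proof}

\begin{lemma}\label{L.Stop}
There is $0<c_0\le1$ with the following property. Let $g\in\Hi_1$, let $0<\sigma<1$, and let $\cJ$ be a family of disjoint dyadic intervals properly contained in a dyadic interval $R$. If $|g|\le\sigma$ on $T(\cJ)$, then
\[
|g(z_R)|\le\sigma^{c_0\sum_{J\in\cJ}|J|/|R|}.
\]
\end{lemma}

\begin{proof}
We may assume that $\cJ$ is finite. Let $U=\sum_{J\in\cJ}G(\cdot,z_J)$, and let $D_J$ be the closed disc of radius $r$ about $z_J$. By \eqref{eq.r}, $D_J\subseteq T(J)$. The family $\cJ$ is $1$-Carleson, so $U\le C$ on $\Omega=\bbH\setminus\bigcup_JD_J$ and on each $\partial D_J$. Also $U\to0$ at $\bbR\cup\{\infty\}$. The function
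\[
\log|g|+C^{-1}\log(1/\sigma)\,U
\]
is subharmonic on $\Omega$, and its upper limit at every boundary point is at most $0$. Hence it is at most $0$ at $z_R\in\Omega$. Finally, \eqref{eq.G} gives $G(z_R,z_J)\ge|J|/(3|R|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Decomposition}]
Define $\alpha$ by $2\alpha=\beta^{2/c_0}$, so that $2\alpha<\beta$.

We construct a family of \emph{stopping intervals}. The first generation consists of $[2^n,2^{n+1})$ and $[-2^{n+1},-2^n)$ for $n\in\bbZ$. Given a stopping interval $R$, choose $j(R)$ with $|g_{j(R)}(z_R)|>\beta$. The successors of $R$ are the maximal dyadic $J\subseteq R$ such that $|g_{j(R)}|\le2\alpha$ on $T(J)$. They are proper subintervals, and by Lemma~\ref{L.Stop} their total length is at most $|R|/2$. So the stopping intervals form a $2$-Carleson family.

Let $\cS_0$ consist of the dyadic intervals with $0$ as an endpoint. This family is $2$-Carleson, and we label its members arbitrarily. Every $I\notin\cS_0$ lies in a smallest stopping interval $R(I)$, and we put $t(I)=j(R(I))$. By construction,
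\begin{equation}\label{eq.sup}
\sup_{T(I)}|g_{t(I)}|>2\alpha\qquad(I\notin\cS_0).
\end{equation}

Let $\cS_1$ consist of the intervals that lie in some stopping interval and share an endpoint with it. The dyadic subintervals of a dyadic $K$ that share an endpoint with $K$ have total length $3|K|$. If $I\subseteq K\subseteq R$ and $I$ shares an endpoint with $R$, then it shares one with $K$. Therefore $\cS_1$ is $9$-Carleson.

Let $\cS_2$ consist of those $I\notin\cS_0$ with $\inf_{T(I)}|g_{t(I)}|<\alpha$. For such $I$ and $g=g_{t(I)}$, \eqref{eq.sup} gives a point of $T(I)$ at which $|g'|\ge\alpha/(2|I|)$. Since $|g'|^2$ is subharmonic,
\[
\int_{T^+(I)}|g'|^2y\,dA\ge c\alpha^2|I|.
\]
On the other hand, $\int_{K\times(0,|K|)}|g'|^2y\,dA\le C|K|$ for every interval $K$ and every $g\in\Hi_1$ (\cite[\S VI.3]{Ga}). The sets $T^+(I)$ have bounded overlap. So for a dyadic $K$ and a stopping interval $R$,
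\[
\sum\{|I|:I\in\cS_2,\ I\subseteq K,\ R(I)=R\}\le C\alpha^{-2}\min(|K|,|R|).
\]
The only $R$ that occur are those contained in $K$ and the smallest one containing $K$. Summing over them shows that $\cS_2$ is $C\alpha^{-2}$-Carleson.

Put $\cS=\cS_0\cup\cS_1\cup\cS_2$. Then \eqref{D.1} holds. Suppose that $I,J\notin\cS$ are adjacent. As $I\notin\cS_1$, the closure of $I$ lies in the interior of $R(I)$, and $|I|\le|R(I)|/4$. So $J$ meets $R(I)$ and is shorter than it, which gives $J\subseteq R(I)$ and $R(J)\subseteq R(I)$. By symmetry $R(I)=R(J)$, and \eqref{D.2} follows.
\end{proof}

\section{Ulam stability -- from groups to \texorpdfstring{$\Hi$}{H-infinity}}\label{S.Groups}

In this section we prove Theorem~\ref{T.Helly}. The proof rests on the following proposition, which attaches three analytic functions to each element of the group $\{\pm1\}^N$.

\begin{proposition}\label{P.Signs}
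For every $0<\beta<1$ there are $n$ and $0<\gamma<\alpha<1$ with the following property. Suppose that $g_1,\dots,g_N\in\Hi_1$ and $\max_j|g_j|>\beta$ on $\bbH$. Then there are $b_1,\dots,b_n\in\Hi_1$ such that for all $w_1,\dots,w_n\in\bbC$ the set
\[
W=\{z\in\bbH:|b_j(z)-w_j|\le\gamma\text{ for all }j\}
\]
admits a map $t\colon W\to\{1,\dots,N\}$ satisfying the following.
\begin{enumerate}
\item\label{S.1} $|g_{t(z)}(z)|\ge\alpha$ for all $z\in W$.
\item\label{S.2} For every $u\in\{\pm1\}^N$ there is a set $F_u\subseteq\Hi_1$ of at most three functions such that, if $z,z'\in W$ and $|f(z)-f(z')|\le2\gamma$ for all $f\in F_u$, then $u(t(z))=u(t(z'))$.
\end{enumerate}
\end{proposition}

The sets $F_u$ come from the next lemma. It uses the familiar device of replacing a Green potential by the logarithm of a quotient of Blaschke products.

\begin{lemma}\label{L.Read}
For all $\Lambda,L\ge1$ there is $\gamma>0$ with the following property. Let $\cS$ be $\Lambda$-Carleson and let $\chi\colon\bbH\to[-1,1]$ be smooth. Assume that $y^2|\Delta\chi|\le L$ and that $X=\{\Delta\chi\ne0\}$ is contained in $T(\cS)$. Then there is a set $F\subseteq\Hi_1$ of at most three functions such that
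\[
|\chi(z)-\chi(z')|\le1
\]
whenever $z,z'$ have distance at least $r$ from $X$ and $|f(z)-f(z')|\le2\gamma$ for all $f\in F$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of points at distance at least $r$ from $X$. We may assume that $\Omega\ne\emptyset$. All constants chosen below depend only on $\Lambda$ and $L$.

Put $d\nu=(2\pi)^{-1}\Delta\chi\,dA$ and $V(z)=\int G(z,\zeta)\,d\nu(\zeta)$. By Lemma~\ref{L.Green}\eqref{G.2} there is $M\ge1$ with $\int G(z,\zeta)\,d|\nu|(\zeta)\le M$ for all $z$. The potential $V$ is continuous and $\Delta V=-\Delta\chi$ as distributions. So $h=\chi+V$ is harmonic and $|h|\le M+1$. With $\tilde h$ a harmonic conjugate, let
\[
f_0=\exp(h-M-1+i\tilde h).
\]
Then $e^{-2M-2}\le|f_0|\le1$.

Cut each box $T(I)$, $I\in\cS$, into $q^2$ congruent rectangles. For each such rectangle $Q$ that meets $X$, choose $\zeta_Q\in Q\cap X$; the other rectangles are discarded. If $z\in\Omega$, then $G(z,\cdot)$ is positive and harmonic on the open disc of radius $r$ about $\zeta_Q$. The diameter of $Q$ is at most $C/q$. By Harnack's inequality we can therefore fix $q$ so that
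\[
|G(z,\zeta)-G(z,\zeta_Q)|\le\frac{G(z,\zeta)}{8M}\qquad(z\in\Omega,\ \zeta\in Q).
\]
Consequently $|V-\sum_Q\nu(Q)G(\cdot,\zeta_Q)|\le1/8$ on $\Omega$. Applying Lemma~\ref{L.Green}\eqref{G.1} $q^2$ times gives a constant $M'$ with $\sum_QG(\cdot,\zeta_Q)\le M'$ on $\Omega$.

Fix an integer $P\ge8M'$, and choose integers $m_Q$ with $|m_Q-P\nu(Q)|\le1$. Since $|\nu(Q)|\le L$, we have $|m_Q|\le PL+1$. Let $B_\pm$ be the Blaschke product with a zero of multiplicity $\max(\pm m_Q,0)$ at each $\zeta_Q$. On $\Omega$ we have $|B_\pm|\ge e^{-(PL+1)M'}$ and
\[
\Bigl|\chi-(M+1)-\log|f_0|-\frac1P\log|B_+|+\frac1P\log|B_-|\Bigr|\le\frac14.
\]
Let $F=\{f_0,B_+,B_-\}$, and let $\lambda>0$ be the smaller of our two lower bounds for the moduli of these functions on $\Omega$. For $z,z'$ as in the statement, each of the three logarithms changes by at most $2\gamma/\lambda$. Thus $|\chi(z)-\chi(z')|\le1/2+6\gamma/\lambda$, and $\gamma=\lambda/12$ works.
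\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Signs}]
Take $\alpha$, $\cS$ and the labels $t(I)$ from Proposition~\ref{P.Decomposition}, and let $\cS'=(\cS^+)^+$. The Carleson constants of $\cS'$ and $(\cS')^+$ are bounded in terms of $\beta$.

Each $T^+(I)$ meets at most $81$ of the sets $T^+(J)$, itself included. So we can colour the dyadic intervals with $81$ colours in such a way that distinct intervals of the same colour have disjoint sets $T^+(I)$. For a colour $e$ and a point $p\in T$, let
\[
Z(e,p)=\{A_I(p):I\in\cS'\text{ has colour }e\}.
\]
By \eqref{eq.r}, distinct points of $Z=Z(e,p)$ are more than $2r$ apart. Lemma~\ref{L.Green}\eqref{G.1} therefore gives $0<\eta<1$, depending only on $\beta$, such that the Blaschke product $b_Z$ with zero set $Z$ satisfies
\begin{equation}\label{eq.b}
|b_Z(z)|\ge
\begin{cases}
\eta\,\rho(z,\zeta)&\text{if $\zeta\in Z$ and $\rho(z,\zeta)<r$,}\\
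\eta&\text{if there is no such $\zeta$.}
\end{cases}
\end{equation}
Here $b_\emptyset=1$. Put $\kappa=\min(r,\beta/4)$ and $s=\eta\kappa/3$. Fix a finite $s$-dense subset of $T$. Let $b_1,\dots,b_n$ be the products $b_{Z(e,p)}$, where $e$ is a colour and $p$ lies in this subset. Then $n$ depends only on $\beta$, and
\begin{equation}\label{eq.cover}
\min_j|b_j(z)|\le s\qquad(z\in T(\cS')).
\end{equation}

We require $\gamma\le s$ and $\gamma<\alpha$. Fix $w_1,\dots,w_n$. In each of the two cases below we define $t$ satisfying \eqref{S.1}. For each $u\in\{\pm1\}^N$ we also define a smooth function $\chi_u\colon\bbH\to[-1,1]$ such that
\begin{enumerate}
\item[(a)] $y^2|\Delta\chi_u|\le C$ and $\{\Delta\chi_u\ne0\}\subseteq T((\cS')^+)$,
\item[(b)] each $z\in W$ has distance at least $r$ from $\{\Delta\chi_u\ne0\}$, and $\chi_u(z)=u(t(z))$.
\end{enumerate}
Since distinct signs differ by $2$, Lemma~\ref{L.Read} then gives \eqref{S.2}, after we decrease $\gamma$ to a value that still depends only on $\beta$.

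\smallskip\noindent
\emph{Case 1: $|w_j|\le2s$ for some $j$.} Write $b_j=b_Z$. Every $z\in W$ satisfies $|b_Z(z)|\le3s=\eta\kappa$. By \eqref{eq.b} it is within $\kappa$ of a unique $\zeta\in Z$. For each $\zeta\in Z$ choose $l(\zeta)$ with $|g_{l(\zeta)}(\zeta)|>\beta$, and put $t(z)=l(\zeta)$. By \eqref{eq.SP}, $|g_{t(z)}(z)|\ge\beta-2\kappa\ge\alpha$.

Fix a smooth $\theta\colon\bbC\to[0,1]$ that equals $1$ on $\{|w|\le1/16\}$ and has compact support in $\{|w|<1/8\}$. Write $\zeta_I$ for the point of $Z$ in $T(I)$, if there is one, and let
\[
\chi_u(z)=\sum_{\zeta_I\in Z}u(l(\zeta_I))\,\theta\Bigl(\frac{z-\zeta_I}{|I|}\Bigr).
\]
The summands are supported in the disjoint sets $T^+(I)$, which gives (a). By \eqref{eq.r}, $\chi_u$ equals $u(l(\zeta))$ on the disc of radius $2r$ about $\zeta\in Z$. Since $\kappa\le r$, this gives (b).

\smallskip\noindent
\emph{Case 2: $|w_j|>2s$ for all $j$.} Every $z\in W$ satisfies $\min_j|b_j(z)|>s$. By \eqref{eq.cover}, $z\in T(I)$ for some $I\notin\cS'$. Put $t(z)=t(I)$. Then \eqref{S.1} holds by Proposition~\ref{P.Decomposition}\eqref{D.1}.

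Fix a smooth $\theta\ge0$ with compact support in $T^+$ and with $\theta=1$ on $T$. Let
\[
\theta_I=\frac{\theta\circ A_I^{-1}}{\sum_J\theta\circ A_J^{-1}},\qquad\chi_u=\sum_Iu(t(I))\,\theta_I,
\]
where both sums run over all dyadic intervals. The denominator is at least $1$ and has at most nine nonzero terms at each point, so $y^2|\Delta\chi_u|\le C$.

If $I\notin\cS^+$, then all intervals adjacent to $I$ have label $t(I)$, by Proposition~\ref{P.Decomposition}\eqref{D.2}. So $\chi_u=u(t(I))$ and $\Delta\chi_u=0$ on $T(I)$. This gives (a). If $I\notin\cS'$, the same applies to every interval adjacent to $I$, so $\Delta\chi_u=0$ on $T^+(I)$. Together with \eqref{eq.r}, this gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Helly}]
We may assume that $\varepsilon<1$. Take $n$, $\gamma$ and $\alpha$ from Proposition~\ref{P.Signs} with $\beta=\varepsilon/3$, and put $k=n+9$. Suppose that $\varphi$ is $(k,\gamma)$-local and that $d(\varphi,m)>\varepsilon$ for all $m\in\fM$.

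Since $\fM$ is compact, there are $f_1,\dots,f_N\in\Hi_1$ with $\max_j|f_j-\varphi(f_j)|>\varepsilon$ on $\fM$. Locality gives $|\varphi(f_j)|\le2$. So Proposition~\ref{P.Signs} applies to $g_j=(f_j-\varphi(f_j))/3$. Use it with $w_j=\varphi(b_j)$. Then $W$ is the set of $\gamma$-witnesses for $\{b_1,\dots,b_n\}$. Since $k=n+9$, any nine functions in $\Hi_1$ have a $\gamma$-witness in $W$.

Define $\pi\colon\{\pm1\}^N\to\{\pm1\}$ by
\[
\pi(u)=u(t(z)),\qquad\text{where $z\in W$ is a $\gamma$-witness for $F_u$.}
\]
By Proposition~\ref{P.Signs}\eqref{S.2}, the value does not depend on $z$. Given $u$ and $v$, we can compute $\pi(u)$, $\pi(v)$ and $\pi(uv)$ at a common witness for $F_u\cup F_v\cup F_{uv}$. Hence $\pi$ is a group homomorphism. Clearly $\pi(-1)=-1$.

Let $u_j$ be the element with $-1$ in coordinate $j$ and $1$ elsewhere. Since $u_1\cdots u_N=-1$, there is $j$ with $\pi(u_j)=-1$. Choose a $\gamma$-witness $z\in W$ for $F_{u_j}\cup\{f_j\}$. Then $u_j(t(z))=-1$, which means that $t(z)=j$. By Proposition~\ref{P.Signs}\eqref{S.1},
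\[
\alpha\le|g_j(z)|=\tfrac13|f_j(z)-\varphi(f_j)|\le\gamma/3.
\]
This contradicts $\gamma<\alpha$.
\end{proof}

Lemma~\ref{L.Basic}\eqref{B.3}, Proposition~\ref{P.Local} and Theorem~\ref{T.Helly} already solve the problem from the introduction.

\begin{corollary}\label{C.AMNM}
For every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-homomorphism $\Hi\to\bbC$ is within $\varepsilon$ of a homomorphism. In particular, $\Hi$ is AMNM. \qed
\end{corollary}

\section{The linear estimate and closure properties}\label{S.Closure}

The following is Theorem~\ref{T.Main}.

\begin{theorem}\label{T.Main+}
There is a constant $C$ such that every $\delta$-homomorphism from a Douglas algebra into an abelian von Neumann algebra is within $C\delta$ of a homomorphism.
\end{theorem}

We first improve the estimate in Corollary~\ref{C.AMNM}, then enlarge the domain, and finally enlarge the target.

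We return to the disc and use Hoffman's theory (\cite{Ho}, \cite[\S\S X.1--X.2]{Ga}). For each $m\in\fM$ there is a map $L_m\colon\bbD\to\fM$ with $L_m(0)=m$ such that $f\circ L_m$ is analytic for all $f\in\Hi$. Writing $Df(m)=(f\circ L_m)'(0)$, we need two facts, both of which are elementary when $m\in\bbD$.
\begin{enumerate}
\item[(H1)] If $L_m$ is not constant, then some $b\in\Hi_1$ has $b(m)=0$ and $|Db(m)|\ge1/2$.
\item[(H2)] If $B$ is a Blaschke product with $B(m)=0$ and $DB(m)=0$, then $B=B_1B_2$ for Blaschke products with $B_1(m)=B_2(m)=0$.
\end{enumerate}
It follows that every $h\in\Hi_1$ with $h(m)=Dh(m)=0$ is a product of two functions in $\Hi_1$ that vanish at $m$. To see this for $h\ne0$, write $h=Bg$ with $B$ a Blaschke product and $g\in\Hi_1$ zero-free on $\bbD$. If $g(m)=0$, use $h=(B\sqrt g)\sqrt g$. Otherwise (H2) applies to $B$.

\begin{lemma}\label{L.Linear}
If $\delta$ is sufficiently small, then every almost unital $\delta$-homomorphism $\varphi\colon\Hi\to\bbC$ is within $60\delta$ of a character.
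\end{lemma}

\begin{proof}
The function $m\mapsto d(\varphi,m)$ is lower semicontinuous on $\fM$. Let $m$ be a minimizer and put $D=d(\varphi,m)$. By Proposition~\ref{P.Local} and Theorem~\ref{T.Helly} we may assume that $D\le1/24$.

If $L_m$ is not constant, take $b$ from (H1) and let $w=\varphi(b)/Db(m)$, so that $|w|\le2D$. For $f\in\Hi_1$ put $\lambda_f=Df(m)/Db(m)$, so that $|\lambda_f|\le2$. If $L_m$ is constant, put $b=0$, $w=0$ and $\lambda_f=0$. In both cases $Df(m)w=\lambda_f\varphi(b)$, and the function
\[
h=\tfrac14\bigl(f-f(m)-\lambda_fb\bigr)\in\Hi_1
\]
satisfies $h(m)=Dh(m)=0$. Factoring $h$ as above gives $|\varphi(h)|\le D^2+\delta$. By Lemma~\ref{L.Basic}\eqref{B.1} and almost unitality,
\[
|\varphi(f)-f(m)-\lambda_f\varphi(b)|\le4(D^2+\delta)+24\delta+2\delta=4D^2+30\delta.
\]
The Taylor coefficients of $f\circ L_m$ have modulus at most $1$, so
\[
|f(L_m(w))-f(m)-\lambda_f\varphi(b)|\le2|w|^2\le8D^2.
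\]
Thus $D\le d(\varphi,L_m(w))\le12D^2+30\delta\le D/2+30\delta$.
\end{proof}

\begin{lemma}\label{L.Douglas}
If $\delta$ is sufficiently small, then for every Douglas algebra $A$, every $\delta$-homomorphism $\varphi\colon A\to\bbC$ is within $186\delta$ of a homomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{L.Basic}\eqref{B.3} we may assume that $\varphi$ is almost unital. Its restriction to $\Hi$ is within $60\delta$ of some $m\in\fM$. By the Chang--Marshall theorem (\cite[Chapter~IX]{Ga}), the functions $\bar uh$, where $h\in\Hi$ and $u$ is inner with $\bar u\in A$, form a dense subalgebra $A^0$ of $A$.

For such $u$ we have $2|\varphi(u)|\ge|\varphi(u)\varphi(\bar u)|\ge1-3\delta$. So $|u(m)|\ge1/4$ when $\delta$ is small. Applying this to all powers of $u$ gives $|u(m)|=1$. The formula $m(\bar uh)=h(m)/u(m)$ therefore defines a contractive homomorphism on $A^0$, which extends to $A$.

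If $a=\bar uh\in A_1$, then $h\in\Hi_1$ and
\[
|\varphi(a)-m(a)|=|\varphi(a)u(m)-h(m)|\le120\delta+|\varphi(a)\varphi(u)-\varphi(h)|+60\delta\le181\delta.
\]
Density and Lemma~\ref{L.Basic}\eqref{B.2} extend this to all of $A_1$, at the cost of another $5\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Main+}]
Let $\varphi\colon A\to M$ be as in the statement. Since $d(\varphi,0)\le2$, we may assume that $\delta$ is small enough for Lemma~\ref{L.Douglas}. Write $M=C(Y)$ with $Y$ compact and extremally disconnected. Let $X$ be the weak* compact space of homomorphisms $A\to\bbC$. The set
\[
R=\{(y,m)\in Y\times X:|\varphi(a)(y)-m(a)|\le186\delta\text{ for all }a\in A_1\}
\]
is closed, and by Lemma~\ref{L.Douglas} it projects onto $Y$. Gleason's theorem \cite{Gl} says that every continuous surjection from a compact Hausdorff space onto such a space $Y$ has a continuous section. Let $y\mapsto(y,m_y)\in R$ be a continuous section. Then $\Phi(a)(y)=m_y(a)$ defines a homomorphism with $d(\varphi,\Phi)\le186\delta$.
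\end{proof}

\section{Examples and non-examples}\label{S.Examples}

Both subsections use the following observation.

\begin{lemma}\label{L.Part}
If $m\in\fM$, $z\in\bbD$ and $\|m-\ev_z\|<1$, then $m=\ev_\zeta$ for $\zeta=m(\id)$, where $\zeta\in\bbD$ and $\rho(z,\zeta)\le\|m-\ev_z\|$.
\end{lemma}

\begin{proof}
Applying $m-\ev_z$ to the disc automorphism that vanishes at $z$ gives
\[
\Bigl|\frac{\zeta-z}{1-\bar z\zeta}\Bigr|\le\|m-\ev_z\|<1.
\]
So $\zeta\in\bbD$, and $f-f(\zeta)$ is divisible by $\id-\zeta$ for every $f\in\Hi$.
\end{proof}

\subsection{Failure of stability for abelian C*-algebra targets}\label{S.Counter}

We show that the corrections of a continuous family of functionals cannot always be chosen continuously. The tool is Sobczyk's theorem \cite{So}: if $E\subseteq E'$ are separable Banach spaces, then a weak* null sequence of functionals of norm at most $a$ on $E$ extends to a weak* null sequence of functionals of norm at most $2a$ on $E'$.

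\begin{proposition}\label{P.Counter}
For $0<\sigma<1$ let
\[
Y_\sigma=\{m+\psi:m\in\fM,\ \psi\in(\Hi)^*,\ \|\psi\|\le\sigma\},
\]
with the weak* topology. Define $\varphi\colon\Hi\to C(Y_\sigma)$ by $\varphi(f)(y)=y(f)$. Then $\|\varphi(fg)-\varphi(f)\varphi(g)\|\le4\sigma\|f\|\|g\|$, and $d(\varphi,\Phi)\ge1-\sigma$ for every homomorphism $\Phi\colon\Hi\to C(Y_\sigma)$.
\end{proposition}

\begin{proof}
The space $Y_\sigma$ is compact. Expanding $y=m+\psi$ bounds the defect by $3\sigma+\sigma^2$.

Suppose that $D=d(\varphi,\Phi)<1-\sigma$. If $y=\ev_z+\psi$ with $z\in\bbD$ and $\|\psi\|\le\sigma$, then $f\mapsto\Phi(f)(y)$ is a homomorphism at distance less than $1$ from $\ev_z$. It is therefore nonzero, and by Lemma~\ref{L.Part} it is evaluation at the point $\Phi(\id)(y)\in\bbD$.

Say that a closed subspace $E\subseteq\Hi$ \emph{controls} $h\in C(Y_\sigma)$ if $h(y_j)-h(y'_j)\to0$ whenever $y_j,y_j'\in Y_\sigma$ and $y_j-y'_j\to0$ pointwise on $E$. By the Stone--Weierstrass theorem, each $h$ is controlled by a separable subspace. Fix a separable $E$ that controls $\Phi(\id)$. By the previous paragraph,
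\begin{equation}\label{eq.same}
\Phi(f)(y)=\Phi(f)(y')\qquad(f\in\Hi)
\end{equation}
whenever $y,y'$ agree on $E$ and each of them is within $\sigma$ of an evaluation at a point of $\bbD$.

By Fatou's theorem and separability, there is a boundary point at which all $f\in E$ have nontangential limits. Let $z_j$ converge to it radially, so fast that $\prod_{i\ne j}\rho(z_i,z_j)\to1$. Let $b$ be the Blaschke product with zeros $z_j$, and put $L_j(w)=(w+z_j)/(1+\bar z_jw)$. Then $b(L_j(w))=wg_j(w)$ with $g_j\in\Hi_1$ and $|g_j(0)|\to1$. By the Schwarz--Pick lemma, $g_j-g_j(0)\to0$ pointwise, so
\begin{equation}\label{eq.thin}
|b(L_j(t))-b(L_j(-t))|\to2t\qquad(0<t<1).
\end{equation}
Fix a separable $E'\supseteq E$ that controls $\Phi(b)$.

Let $w,w'\in\bbD$ satisfy $\rho(w,w')\le\sigma/4$, and write $p_j=\ev_{L_j(w)}$ and $p'_j=\ev_{L_j(w')}$. By \eqref{eq.SP}, $\|p_j'-p_j\|\le\sigma/2$. Both $L_j(w)$ and $L_j(w')$ converge nontangentially to our boundary point, so $p'_j-p_j\to0$ pointwise on $E$. The theorems of Sobczyk and Hahn--Banach give $\psi_j\in(\Hi)^*$ of norm at most $\sigma$ that agree with $p'_j-p_j$ on $E$ and tend to $0$ pointwise on $E'$. By \eqref{eq.same} and the choice of $E'$,
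\[
\Phi(b)(p'_j)-\Phi(b)(p_j)=\Phi(b)(p_j+\psi_j)-\Phi(b)(p_j)\to0.
\]

Now fix $t$ with $D<t<1$. Joining $-t$ to $t$ by finitely many such steps gives
\[
\Phi(b)(\ev_{L_j(t)})-\Phi(b)(\ev_{L_j(-t)})\to0.
\]
Since $\|\Phi(b)-\varphi(b)\|\le D$, \eqref{eq.thin} implies $2t\le2D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Counter}]
Let $Y$ be the one-point compactification of the disjoint union of the spaces $Y_{1/n}$, $n\ge2$. Given $\delta$, choose $n\ge4/\delta$, and use the map of Proposition~\ref{P.Counter} into the direct summand $C(Y_{1/n})$ of $C(Y)$. Cutting a homomorphism down to this summand does not increase its distance from that map.
\end{proof}

\subsection{Quotients by inner functions}\label{S.Quotients}

For C*-algebras, stability passes to quotients (\cite[\S4]{AFT}). Corollary~\ref{C.Quotient} describes when this happens for $\Hi/u\Hi$.

\begin{proof}[Proof of Corollary~\ref{C.Quotient}]
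We identify functionals on $\Hi/u\Hi$ with functionals on $\Hi$ that annihilate $u\Hi$. This preserves both norms and multiplicative defects.

Assume the weak embedding property. Fix $\varepsilon>0$ and the corresponding $\eta$. Let $\varphi$ annihilate $u\Hi$ and have defect at most $\delta$, where $C\delta<\min(\varepsilon,\eta)$ for the constant of Theorem~\ref{T.Main}. Then $\varphi$ is within $C\delta$ of zero or of some $m\in\fM$. In the second case $|u(m)|<\eta$. Choose a net $z_i\to m$ in $\bbD$. Eventually $z_i$ is within $\varepsilon$ of a zero $\zeta_i$ of $u$. A cluster point $m'\in\fM$ of $(\zeta_i)$ annihilates $u\Hi$, and $\|m-m'\|\le2\varepsilon$ by \eqref{eq.SP}. So $\|\varphi-m'\|\le3\varepsilon$.

Conversely, assume that the quotient is AMNM, and fix $0<\varepsilon<1/2$. If $|u(z)|<\eta$, then $\ev_z$ has norm less than $\eta$ on $u\Hi$. By the Hahn--Banach theorem it is within $\eta$ of a functional $\varphi$ that annihilates $u\Hi$, and the defect of $\varphi$ is at most $3\eta+\eta^2$. If $\eta$ is small in terms of $\varepsilon$, there is then a homomorphism $m$ with $m(u)=0$ and $\|m-\ev_z\|<\varepsilon$. It is nonzero, and by Lemma~\ref{L.Part} it is evaluation at a zero of $u$ within $\varepsilon$ of $z$.
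\end{proof}

Jarosz \cite{Ja} proved that $\Hi/B\Hi$ is AMNM when $B$ is a finite product of interpolating Blaschke products, and stated the converse for Blaschke products $B$. Corollary~\ref{C.Quotient} shows that this converse needs to be amended. The later paper \cite{GMN} contains Blaschke products with the weak embedding property that are not such finite products.

\section{Open problems}\label{S.Open}

Our results leave the following questions unanswered.

\begin{question}
For which compact Hausdorff spaces $Y$ are approximate homomorphisms $\Hi\to C(Y)$ close to homomorphisms?
\end{question}

\begin{question}
Is every approximate endomorphism of $\Hi$ close to an endomorphism?
\end{question}

\begin{question}
Does Theorem~\ref{T.Helly} hold for the algebra of bounded analytic functions on an arbitrary plane domain?
\end{question}

\end{document}
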